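\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\haus}{{\cal H}^1}
\newcommand{\Om}{\Omega}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\ep}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE Regularity of stable critical points of the\\[2mm]
Mumford-Shah functional in the plane}

\vspace{8mm}
\begin{minipage}{11.5cm}
\centerline{\bf Abstract}
\noindent We show that the regularity predicted by the Mumford-Shah conjecture does not require minimality. Let $K$ be a closed rectifiable set of finite length in a planar domain. If the homogeneous Mumford-Shah functional has zero first variation and nonnegative second variation at a pair $(u,K)$, then $K$ is locally a finite union of $C^{1,\gamma}$ arcs, which end at crack tips or meet at balanced junctions. If $K$ has locally finitely many connected components, the vanishing of the first variation is enough.
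\end{minipage}
\end{center}

\section{Introduction}

The subject of this paper is the regularity of critical points of the Mumford-Shah functional (see \cite{MS})
\begin{equation}\label{ms}
\int_{\Om\setminus K}|\nabla u|^2\,dx+\haus(K),
\end{equation}
where $\Om$ is an open subset of the plane. Here $K$ is a relatively closed, countably $\haus$-rectifiable subset of $\Om$ of finite length, and $u\in H^1_{loc}(\Om\setminus K)$ has a square integrable gradient. As usual we discard irrelevant null sets, and assume that every disc centred on $K$ meets $K$ in a set of positive length.

Let ${\cal D}$ be the space of functions in $H^1(\Om\setminus K)$ that vanish outside a compact subset of $\Om$. For $\varphi\in{\cal D}$ and $X\in C_c^\infty(\Om;\R^2)$ put $\Phi_t={\rm id}+tX$, and let $F(t)$ be the value of (\ref{ms}) at the pair
$$\big((u+t\varphi)\circ\Phi_t^{-1},\ \Phi_t(K)\big).$$
We call $(u,K)$ a {\it critical point\/} if $F'(0)=0$ for all $\varphi$ and $X$. We call it {\it stable\/} if, in addition, $F''(0)\ge0$ for all $\varphi$ and $X$. Along a smooth portion of $K$, criticality reduces to the Euler conditions:
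\begin{description}
\item[(a)] $\Delta u=0$ away from $K$;
\item[(b)] $\partial_\nu u=0$ on each face of $K$;
\item[(c)] the jump of $|\nabla u|^2$ across $K$ equals the curvature of $K$.
\end{description}

How much information do these infinitesimal conditions contain? Dal Maso, Mora and Morini \cite{DMM} used the calibrations of \cite{ABD} to show that they imply minimality in small domains when $K$ is a segment, under a nondegeneracy assumption. This was extended to analytic curves in \cite{MM} and to a straight triple junction in \cite{Mo}. The second variation was studied in \cite{CMM}, and its strict positivity was shown to imply local minimality in \cite{BM}. All these results assume from the outset that $K$ is regular.

The regularity of $K$ has been proved for minimizers. Mumford and Shah conjectured that $K$ is then a locally finite union of $C^1$ arcs. Bonnet \cite{Bo} treated isolated components of $K$. After the further work in \cite{BD,DL,AM,DLFG}, the conjecture was settled in 2026 by Deangelis \cite{Dea}; see also \cite{OA}. This theory, presented in \cite{Da,DLF}, uses minimality for the density estimates, for compactness, and for $\ep$-regularity. It relies on competitors in which parts of $K$ are erased or created, and these are not available for a stable critical point.

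In this paper we prove that the first and second variations suffice. If $(u,K)$ is a stable critical point, then every $x_0\in K$ is the centre of a disc in which one of the following holds:
\begin{description}
\item[(i)] $K$ consists of $N\ge2$ arcs of class $C^{1,1}$ that start at $x_0$ and are otherwise disjoint. Their unit tangents at $x_0$ are distinct and add up to zero, and $\nabla u$ is bounded.
\item[(ii)] $K$ is a single arc of class $C^{1,\gamma}$, $\gamma>0$, ending at $x_0$, and $|\nabla u(x)|^2\le C/|x-x_0|$. Up to a rotation, a sign and an additive constant, the blow-up of $u$ at $x_0$ is the crack tip $\sqrt{2r/\pi}\,\sin(\theta/2)$.
\end{description}
In either case we say that $K$ is {\it regular at\/} $x_0$. This is the conclusion of the Mumford-Shah conjecture, with triple junctions replaced by arbitrary balanced junctions, all of which do occur for stable critical points. To our knowledge no structure theorem was available in this class. The proof does not use the regularity theory for minimizers.

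There are two main difficulties. The first is that several sheets of $K$ may be tangent at a point and cross infinitely often near it. For stationary networks this is excluded by Allard and Almgren \cite{AA}, but their theorem does not cover the forces exerted by $u$. We view the sheets as colliding particles confined by the pressure $|\nabla u|^2$, and show that their relative energy cannot decay to zero. This uses only the first variation.

The second difficulty is to rule out small isolated pieces of $K$. The idea of adding the second variations along two orthogonal translations of such a piece is taken from \cite{Dea}, where it is applied to minimizers in the whole plane. In a bounded domain the boundary produces an error of the wrong sign. We overcome it by combining translations with a dilation and with two M\"obius transformations.

Our results are interior, concern the functional without fidelity term, and assume that $K$ is closed. We do not know whether a critical point that is not stable can have infinitely many components in a compact set.

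The paper is organized as follows. Section 2 contains the consequences of the first variation and a differential inequality of Carleman type. In Section 3 we treat the model case of a critical point whose set $K$ is connected near $x_0$ (Theorem \ref{model}). In Section 4 we show that stability reduces the general case to this one (Theorem \ref{main}).

\section{Preliminary results}

We identify $\R^2$ with the complex plane and put $\xi\times\eta=\im(\bar\xi\eta)$. We write $\mu$ for the restriction of $\haus$ to $K$, $\tau$ for a unit tangent to $K$, and $\nu=-i\tau$. The notation $A\lesssim B$ means $A\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Constants may depend on $(u,K)$ and on the point under consideration. Throughout, $(u,K)$ is a critical point.

Taking $X=0$ gives $\int\nabla u\cdot\nabla\varphi=0$ for all $\varphi\in{\cal D}$. Hence in every disc $B\subset\subset\Om$ there is $v\in H^1(B)$ with $\nabla u=(\partial_2v,-\partial_1v)$, and $u+iv$ is holomorphic off $K$. Taking $\varphi=0$ gives
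\begin{equation}\label{inner}
\int\tau\cdot DX\,\tau\,d\mu=\int T:DX\,dx,\qquad T:=|\nabla v|^2I-2\nabla v\otimes\nabla v .
\end{equation}
Using radial cut-off functions we obtain, for every centre, a.e.\ $r$, and every $X$ of class $C^1$,
\begin{equation}\label{ball}
\int_{B_r}\tau\cdot DX\,\tau\,d\mu-\int_{B_r}T:DX\,dx=\sum_{K\cap\partial B_r}X\cdot\tau-\int_{\partial B_r}X\cdot Te_r ,
\end{equation}
where $e_r$ is the outer normal and $\tau$ is oriented outwards.

By (\ref{inner}) the symmetric tensor $\tau\otimes\tau\,\mu-T$ is divergence free. Since $T$ is trace free, there is a function $w$ on $B$ such that
\begin{equation}\label{airy}
D^2w=\nu\otimes\nu\,\mu+T,\qquad \Delta w=\mu
\end{equation}
(compare \cite{Le}). In particular $\nabla w\in SBV(B)\subset L^2(B)$, and the two traces of $\nabla w$ differ by $\nu$ at $\mu$-a.e.\ point.

Almost every circle with a given centre meets $K$ in a finite set, and $u$ is bounded on it. Testing with truncations of $u$ shows that $\nabla u=0$ inside the circle wherever $|u|$ exceeds this bound. Only $\nabla u$ matters, so we may assume that $u$ is bounded in any given small disc. Then $u$ is in $SBV$ there, with jump set contained in $K$ (see \cite[Proposition 4.4]{AFP}).

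In the definition of $F$ we may replace $(t\varphi,\,{\rm id}+tX)$ by any smooth path with the same value and velocity at $t=0$ and with supports in a fixed compact set. Indeed, the acceleration contributes to $F''(0)$ only through the first variation, which is zero.

We say that $K$ is {\it connected near\/} $x_0\in K$ if there are discs $B'\subset B\subset\subset\Om$ centred at $x_0$ such that $K\cap B'$ lies in a single component of $K\cap\overline B$, and this component meets $\partial B$. The function $v$ is constant quasi-everywhere on each component of $K\cap\overline B$ (see \cite[Section 4]{DT}). Every point of a nondegenerate continuum is regular for the Dirichlet problem. So in this situation we can normalize $v$ to be continuous in $B'$ and to vanish on $K\cap B'$.

The next lemma is Carleman's classical inequality. It replaces the monotonicity formula of \cite{Bo}. We use polar coordinates with $t=\log r$.

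\begin{lemma}\label{carleman}
Let $f\in H^1(B_R)$ be continuous, harmonic where it is not zero, and equal to zero at some point of every circle $\partial B_r$. Let $H(t)=(\int_0^{2\pi}f^2d\theta)^{1/2}$, and let $A(t)\le2\pi$ be the largest angle of an arc of $\partial B_r$ on which $f\ne0$. Then $\int_{B_r}|\nabla f|^2=HH'$ and, where $H>0$,
\begin{equation}\label{carl}
HH''=\int_0^{2\pi}\Big(f_t-\frac{H'}Hf\Big)^2d\theta+\int_0^{2\pi}f_\theta^2\,d\theta\ \ge\ \frac{\pi^2}{A^2}H^2 .
\end{equation}
Moreover $H'\ge H/2$. If $A\le\pi/\lambda$ on $[t_1,t_2]$, then $H(t_1)\le2H(t_2)e^{-\lambda(t_2-t_1)}$.
\end{lemma}

\proof The identities follow from $\Delta(f^2)=2|\nabla f|^2$, and the inequality in (\ref{carl}) is Wirtinger's. Since $H''\ge H/4$, the function $e^{t/2}(H'-H/2)$ is nondecreasing. Its limit at $-\infty$ is nonnegative, because $H$ is bounded and $H'\ge0$. The last assertion follows by comparison with $H(t_1)\cosh\lambda(t-t_1)$. \qed

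\section{A model case}

In this section stability is not assumed.

\begin{theorem}\label{model}
If $(u,K)$ is a critical point and $K$ is connected near $x_0$, then $K$ is regular at $x_0$.
\end{theorem}

We take $x_0=0$, normalize $v$ as above, and consider only points close to $0$ and small radii. For $x\in K$ put
$$M(x,r):=\frac1{2r}\int_0^{2\pi}v^2(x+re^{i\theta})\,d\theta .$$
By Lemma \ref{carleman}, $M(x,r)$ is nondecreasing in $r$, hence bounded. Since $v^2$ is subharmonic,
\begin{equation}\label{sup}
\sup_{B_r(x)}v^2+\int_{B_r(x)}|\nabla v|^2\lesssim r\,M(x,2r)\lesssim r .
\end{equation}
Let $\Theta:=\lim_{r\to0}M(0,r)$. We call the origin a {\it tip\/} if $\Theta>0$.

\begin{lemma}\label{growth}
For $x\in K$ we have $r\le\mu(B_r(x))\lesssim r$. If the origin is a tip, every sequence $r_j\to0$ has a subsequence along which, after a rotation, $K/r_j$ converges to the negative real axis and $v(r_jz)/\sqrt{r_j}$ converges locally uniformly to $\pm\sqrt{2\Theta/\pi}\,\re\sqrt z$.
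\end{lemma}

\proof The lower bound follows from connectedness. For the upper bound we use a variant of the monotone quantity of \cite{DL}. Put $\ell(r)=\mu(B_r(x))$ and $D(r)=\int_{B_r(x)}|\nabla v|^2$. Formula (\ref{ball}) with $X=z-x$ gives the first of the relations
$$r\Big(\frac\ell r\Big)'\ge\frac1r\int(v_\theta^2-v_t^2)\,d\theta,\qquad
r\Big(\frac Dr\Big)'=\frac1r\int(v_\theta^2+v_t^2)\,d\theta-\frac Dr,\qquad
rM'=\frac Dr-M .$$
The right-hand sides add up to $\frac2r\int v_\theta^2\,d\theta-M\ge0$. So $(\ell+D)/r+M$ is nondecreasing, and $\ell/r$ is bounded.

By (\ref{sup}) the rescaled functions are equicontinuous and locally bounded in $H^1$. A limit vanishes on the limit of $K/r_j$, which meets every circle about the origin, and it is harmonic elsewhere. For this limit $M\equiv\Theta$, so $H''=H/4$. By (\ref{carl}) it is homogeneous of degree $1/2$ and gives equality in Wirtinger's inequality. This identifies the function, and therefore also the limit set. \qed

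\begin{lemma}\label{grad}
If the origin is not a tip, then $\nabla v$ is bounded near it. If it is a tip, then $|\nabla v(z)|^2\lesssim1/|z|$.
\end{lemma}

\proof We claim that there is $\ep_0>0$ such that, for $x\in K$,
\begin{equation}\label{lip}
M(x,R)\le\ep_0\quad\Longrightarrow\quad M(x,r)\lesssim r/R\quad\hbox{for }r\le R .
\end{equation}
Take $x$ as origin. Let $\pi+2\sigma$ be the largest angle of an arc of $\partial B_r\setminus K$, with $\sigma=\sigma(t):=0$ if this angle is at most $\pi$. If $\sigma>0$, choose axes such that $K\cap\partial B_r\subset\{x_1\le-r\sin\sigma\}$. Use in (\ref{ball}) smooth approximations of $X=(x_1+r\sin\sigma)^+e_1$. For $K':=K\cap B_r\cap\{x_1>-r\sin\sigma\}$ we get
$$\int_{K'}\tau_1^2\,d\mu\lesssim D(r)+rD'(r).$$
Since $K$ joins the centre to $\partial B_r$, we have $\int_{K'}|\tau_1|\,d\mu\ge r\sin\sigma$. The Cauchy-Schwarz inequality and Lemma \ref{growth} give $\sigma^2\lesssim D/r+D'$. By (\ref{sup}),
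\begin{equation}\label{sig}
\int_{t-1}^t\sigma^2\lesssim M(x,2e^t).
\end{equation}

By (\ref{carl}) the function $y=H'/H\ge1/2$ satisfies $y'\ge1-2\sigma-y^2$. Hence $\eta=(1-y)^+$ satisfies $\eta'\le2\sigma-\eta$, and $\int_{t_1}^{t_2}\eta\le\frac12+2\int_{t_1}^{t_2}\sigma$. It follows that
$$M(x,e^{t_1})\lesssim M(x,e^{t_2})\exp\Big(t_1-t_2+4\int_{t_1}^{t_2}\sigma\Big).$$
If $\ep_0$ is small, this and (\ref{sig}) first give $M(x,r)\lesssim(r/R)^{1/2}$. Then (\ref{sig}) bounds the integral of $\sigma$ over $t<\log(R/2)$, and (\ref{lip}) follows.

If $\Theta=0$, the hypothesis of (\ref{lip}) holds with a fixed $R$ at all points of $K$ near the origin. So $|v|\lesssim{\rm dist}(\cdot,K)$, and $\nabla v$ is bounded. If $\Theta>0$, the blow-ups in Lemma \ref{growth} are Lipschitz away from the origin. So the hypothesis holds with $R=\delta|x|$ for a small fixed $\delta$, and the estimate follows in the same way. \qed

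\begin{lemma}\label{strands}
There are $r_0>0$ and locally Lipschitz functions $\theta_1\le\dots\le\theta_N\le\theta_1+2\pi$ on $(0,r_0)$, with $r\theta_i'\to0$ as $r\to0$, such that in $B_{r_0}$ the measure $\mu$ is the sum of the length measures of the curves $z_i(r)=re^{i\theta_i(r)}$. At a tip we can arrange that $\theta_N-\theta_1\to0$. Otherwise each $\theta_i$ has a limit as $r\to0$.
\end{lemma}

\proof Let $w_r(z)=w(rz)/r$, minus a suitable affine function. By (\ref{airy}) and the last two lemmas, away from the origin the functions $w_r$ are locally uniformly bounded and semiconvex. Let $w_0$ be a limit along a sequence $r\to0$. By the density bounds, $K/r$ converges to the support $K_0$ of $\Delta w_0$, which has locally finite length.

At a tip, $K_0$ is a ray, and $D^2w_0$ is locally bounded on each side of it. Otherwise $w$ is semiconvex near the origin, and $w_0$ is, up to an affine function, its directional derivative there. Then $K_0$ is a cone independent of the sequence, hence a finite union of rays. In both cases all subgradients of $w_0$ at a point $z\ne0$ have the same radial component. Subgradients of $w_r$ accumulate only at subgradients of $w_0$, and the traces of $\nabla w$ differ by $\nu$. Therefore
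\begin{equation}\label{radial}
\nu(z)\cdot z/|z|\to0\quad\hbox{as }z\to0,\hbox{ outside a $\mu$-null set.}
\end{equation}

Consider a square of small fixed side $\delta$, centred at a point of $K_0$ with $1/2\le|z|\le2$, with the ray as horizontal axis. For small $r$ the set $K/r$ lies in a thin horizontal strip of this square. The function $f=\partial_2w_r$ is bounded and varies by $O(\delta)$ along the lower side. Along a.e.\ vertical segment it has jumps $|\nu_2|=1-o(1)$ at the points of $K/r$, while its absolutely continuous part varies by $O(\delta)$. So the number of jumps is bounded and, after subtracting a constant, $f$ is a.e.\ within $1/4$ of an integer.

By the chain rule in $BV$, the nearest integer to $f$ is a $BV$ function. Its derivative is $\nu$ times the length measure of $K/r$, where $\nu_2>0$. Its superlevel sets have normals within $o(1)$ of $e_2$, so they are bounded by Lipschitz graphs with slope $o(1)$. The length measures of these graphs add up to that of $K/r$. The ordered graphs of overlapping squares agree, and we obtain the curves $z_i$. The assertions about the angles follow from the description of $K_0$. \qed

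We call the curves $z_i$ {\it strands}. A {\it bundle\/} is the family of all strands that are asymptotic to the same ray. At a tip all strands form one bundle. The following lemma is the heart of the proof.

\begin{lemma}\label{one}
Every bundle consists of a single strand.
\end{lemma}

\proof Suppose that a bundle has $m\ge2$ strands $z_1,\dots,z_m$, in increasing order of angle, with outward unit tangents $\tau_i$. Write $z_-=z_1$ and $z_+=z_m$, and let $d(r)=|z_+-z_-|=o(r)$. Since $\mu$ has multiplicity one, $d$ does not vanish identically on any interval.

\step{1: balance laws} The bundle lies between two outer regions $G_\pm$, which coincide at a tip. Consecutive strands bound gaps. After decreasing $r_0$, each gap either has positive width for all $r$, or carries $v\equiv0$ by the maximum principle.

In the outer regions and in the open gaps, $\nabla v$ is locally bounded, its nontangential limits are normal to the boundary, and ${\rm div}\,T=0$. So (\ref{inner}) becomes, for Lipschitz $X$ supported near the bundle and away from $0$,
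\begin{equation}\label{force}
\int\sum_i\tau_i\cdot\big(X(z_i)\big)'dr=\int\Big(a\,X(z_+)\cdot n_++b\,X(z_-)\cdot n_-+\sum_lc_l\,X(z_l)\cdot n_l\Big)dr .
\end{equation}
Here $n_\pm=\pm i\tau_\pm$. The pressures are $a=|\nabla v|^2|z_+'|$, with the trace taken from $G_+$, and $b=|\nabla v|^2|z_-'|$, with the trace taken from $G_-$. The last sum contains the analogous terms for the walls of the gaps, and we put $c=\sum_lc_l$.

Define
$$P=\sum_i\tau_i=|P|e^{i\phi},\qquad k=m-|P|,\qquad \delta_\pm=\pm(\arg\tau_\pm-\phi),$$
$$h_+=\sum_i\tau_i\times(z_+-z_i),\qquad h_-=\sum_i\tau_i\times(z_i-z_-).$$
Then $k\asymp\max_i|\tau_i-e^{i\phi}|^2\to0$ as $r\to0$, and $h_\pm\asymp d$. Taking in (\ref{force}) translations and rotations, multiplied by functions of $r$, we find that $P$ and $h_\pm$ are locally Lipschitz and
\begin{gather}
P'=-an_+-bn_-+O(c),\qquad k'=-a\sin\delta_+-b\sin\delta_-+O(c\sqrt k),\label{kin}\\
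h_\pm'=|P|\,|z_\pm'|\sin\delta_\pm+o\big((a+b)d\big)+O(cd).\label{height}
\end{gather}
For (\ref{height}) we used $n_\pm\times(z_+-z_-)=o(d)$.

Next take $X=\xi(r)(\theta-\bar\theta(r))\,iz$, where $\bar\theta$ is the mean of the $\theta_i$ and $\xi\ge0$ has compact support. Let $\alpha_i=\arg\tau_i-\theta_i$, so that $r\theta_i'=\tan\alpha_i$. The integrand on the left of (\ref{force}) is
$$\xi\sum_i(\tan\alpha_i-r\bar\theta')\sin\alpha_i+\xi'\sum_ir(\theta_i-\bar\theta)\sin\alpha_i .$$
The first sum is comparable to $\max_{i,l}|\alpha_i-\alpha_l|^2$, and the second is $O(d\sqrt k+d^2/r)$. Hence
\begin{equation}\label{virial}
\int\xi k\lesssim\int\Big(\xi(a+b+c)d+\xi\frac{d^2}{r^2}+|\xi'|\Big(d\sqrt k+\frac{d^2}r\Big)\Big).
\end{equation}

\step{2: the pressure in the gaps} For every $n$ and all small $r$,
\begin{equation}\label{gap}
\int_{r/2}^rc\le C_n\max_{[r/2,r]}d^{\,n}.
\end{equation}
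Let $s(r)\le d(r)$ be the width of an open gap. Apply Lemma \ref{carleman} to the function equal to $v$ in the gap and to zero elsewhere. First use circles about the origin. Then use circles about a point of the gap at distance $r$ from the origin, with radii between $\Lambda s(r)$ and $r/2$. If $r$ is small and $\Lambda$ is large, all these circles meet the gap in arcs of arbitrarily small angle. So $|v|\le C_ns(r)^n$ in the gap within distance $2s(r)$ of that point.

At this scale the walls are Lipschitz graphs whose distance is comparable to $s(r)$. The Rellich identity bounds the integral of $|\nabla v|^2$ over the walls, within distance $s(r)$ of the point, by $C_ns(r)^{2n-1}$. A covering argument gives (\ref{gap}).

\step{3: the outer pressures} Let $a_0(r)$ be the value of $|\nabla v|^2$ at the midpoint of the arc $G_+\cap\partial B_r$. Define $b_0$ in the same way from $G_-$. Suppose $v\not\equiv0$ in $G_+$; the discussion for $G_-$ is symmetric.

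Given $r_j\to0$, divide lengths by $r_j$, divide $u$ and $v$ by $\sqrt{r_j}$, and rotate so that $z_+(1)=1$. This leaves $k$ unchanged and multiplies the pressures by $r_j$. We call the rescaled radius $s$, and omit the index $j$ from rescaled quantities.

Uniformize $G_+$ near the origin by a half-disc. By reflection, $u+iv$ minus a constant becomes a holomorphic function with a zero of finite order $n\ge1$ at the centre. In logarithmic coordinates $G_+$ is a strip whose sides become straight and whose width tends to some $A>0$. By Carath\'eodory's kernel theorem, the rescaled function
$$U=\pm(u+iv-{\rm const})/\sqrt{a_0(1)}$$
therefore converges to $z^\lambda/\lambda$ in the sector $0<\arg z<A$, where $\lambda=n\pi/A$. In the original variables this gives
\begin{equation}\label{regvar}
a_0(sr)/a_0(r)\to s^{\beta_+}\quad\hbox{as }r\to0,\qquad\beta_+=2\lambda-2,
\end{equation}
locally uniformly in $s>0$. At a tip, Lemma \ref{growth} shows that $\beta_\pm=-1$, and that $ra_0(r)$ and $rb_0(r)$ tend to $\Theta/2\pi$. Otherwise $\beta_\pm\ge0$, because $\nabla v$ is bounded.

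Near the part $1/8\le s\le2$ of the strand $z_+$, the map $U$ is conformal and real on the strand. Let $\zeta$ be its inverse, let $y=U(z_+(s))$, and let $\vartheta(y)=\arg\tau_+$. By Lindel\"of's theorem for Lipschitz domains (see \cite{Po}), $\arg\zeta'$ is a bounded harmonic function with boundary values $\vartheta$. Let $\chi(y)$ be a cut-off function equal to one for $1/5\le s\le3/2$ and supported where $1/8<s<2$. Put
$${\cal C}[f](U)=\frac1\pi\int\frac{f(y)}{y-U}\,dy,$$
so that $\im{\cal C}[f]=f$ on the real axis. Then
\begin{equation}\label{logz}
\log\zeta'=S+{\cal C}[\chi\vartheta],
\end{equation}
where $S$ is real on the interval where $\chi=1$. By reflection, $S$ converges smoothly inside this interval to the logarithm of the derivative of $(\lambda y)^{1/\lambda}$.

We use the $L^q$ boundedness of the Hilbert transform, and Zygmund's theorem on its exponential integrability for small bounded data. Since $\vartheta\to0$ uniformly, $ds/dy$ and $dy/ds$ converge in every $L^q$, $q<\infty$, and
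\begin{equation}\label{press}
a/a_0(1)\to s^{\beta_+}\quad\hbox{in }L^q .
\end{equation}
As the sequence $r_j$ was arbitrary, these convergences hold on every compact interval of radii $s>0$.

\step{4: choice of the scales} In the original variables put
$$p=a_0+b_0,\qquad V=\frac{a_0h_++b_0h_-}m\asymp pd,\qquad E=k+V .$$
We claim that $p>0$ for small $r$, and that $E/(rp)\to0$.

At a tip this is clear, since $rp$ has a positive limit, $k\to0$, and $d=o(r)$. Otherwise let $\kappa(r)=\sup_{(0,r]}\sqrt k$. From $|d'|\lesssim\sqrt k+o(d/r)$ and $d=o(r)$ we get $d\lesssim r\kappa$. By (\ref{kin}), $|(\sqrt k)'|\lesssim a+b+c$. So (\ref{gap}), (\ref{regvar}) and (\ref{press}) give $\kappa\lesssim rp+r^2\kappa^2$, whence $\kappa\lesssim rp$. If $p\equiv0$, then $d\equiv0$, which is impossible. Thus $p>0$ and $E\lesssim r^2p^2$, which proves the claim.

Let $\beta$ be the smallest of the exponents $\beta_\pm$, counting only sides on which $v\not\equiv0$. Then $p$ satisfies (\ref{regvar}) with exponent $\beta$. If one side has a larger exponent, its contribution to $V$ is $o(V)$.

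The function $E/(rp)$ is continuous, tends to zero, and does not vanish identically near $0$. So there are $r_j\to0$ such that its maximum on $(0,r_j]$ is positive and attained at $r_j$. Rescale by $r_j$, and put $\ep^2=E(1)\to0$. Then
\begin{equation}\label{record}
E(s)\le(1+o(1))\,s^{\beta+1}\ep^2,\qquad d(s)\lesssim\ep^2/p(1)\qquad(1/4\le s\le1).
\end{equation}
By Lemma \ref{grad} the rescaled pressures $a,b,c$ are bounded, and they tend to zero uniformly unless the origin is a tip. In the original variables, $d\le r_j$ and $d\lesssim\ep^2/p(r_j)\lesssim\ep^2r_j^{-\beta-1}$ on $[r_j/4,r_j]$. Hence (\ref{gap}), with $n$ large, gives $\int_{1/4}^1c=o(\ep^2)$.

Finally, $\phi\to0$ uniformly and $\phi'\to0$ in $L^q(1/8,2)$. At a tip the second assertion follows from (\ref{kin}), because $a-b\to0$ and $c\to0$ in $L^q$. Otherwise it is immediate.

\step{5: the energy identity} We prove that, for every $s\in[1/2,1]$,
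\begin{equation}\label{law}
E(1)-E(s)=\beta\int_s^1V(\sigma)\,\frac{d\sigma}\sigma+o(\ep^2).
\end{equation}
Consider the side $G_+$, assuming that $v\not\equiv0$ there. Let $y_1=y(1)$ and $J=[y(1/2),y_1]$. We have $\vartheta=\phi+\delta_+$ and $|\delta_+|\lesssim\sqrt k$. The function $\sqrt k$ is uniformly Lipschitz in $s$, and $ds/dy$ is bounded in $L^2$. Therefore
$$|\delta_+|\lesssim\ep+(y-y_1)^{1/2}\qquad\hbox{for }y\ge y_1 .$$
Split $\chi\delta_+=f_1+f_2$, where $f_1$ is the restriction of $\delta_+$ to $[y(1/4),y_1+\ep^2]$. By (\ref{record}), $|f_1|\lesssim\ep$. Moreover $f_2\to0$ uniformly, and $|f_2|\lesssim(y-y_1)^{1/2}$ for $y>y_1$. By dominated convergence,
$$\int\frac{|f_2(y)|}{{\rm dist}(y,J)}\,dy\to0 .$$
So ${\cal C}[f_2]$ tends to zero on $J$, uniformly and in total variation. The same is true of ${\cal C}[\chi\phi]$, because $\chi\phi\to0$ in $H^1$.

Put $Z={\cal C}[f_1]$. By (\ref{logz}) we can write on $J$
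$$\zeta'=\rho^{-1}e^{i\phi+Z},$$
where $\rho>0$, and $\rho^2-s^{\beta_+}$ tends to zero uniformly and in total variation. Since $\im Z=\delta_+$ on $J$ and $a\,ds=a_0(1)\,dy/|\zeta'|$, we have the exact relations
$$-a\sin\delta_+\,ds=a_0(1)\,\rho\,\im e^{-Z}\,dy,\qquad |z_+'|\sin\delta_+\,ds=\rho^{-1}\im e^{Z}\,dy .$$
Together with (\ref{height}) and (\ref{record}) they give
\begin{equation}\label{cosh}
-a\sin\delta_+\,ds+\frac{a_0(1)\rho^2}m\,dh_+=2a_0(1)\,\rho\,\im(\cosh Z-1)\,dy,
\end{equation}
up to a measure of total mass $o(\ep^2)$.

The integral of the right-hand side over any subinterval of $J$ is $o(\ep^2)$. Indeed, $(\cosh Z-1)/\ep^2$ is bounded in the Hardy space $H^2$ of the upper half-plane, because $|f_1|\lesssim\ep$. If the origin is not a tip, this suffices, since $a_0(1)\to0$.

At a tip, $p(1)\asymp1$, so $h_+=O(\ep^2)$ on $[1/4,1]$, while (\ref{height}) gives $h_+'=m\delta_++o(\ep)$. Hence $f_1/\ep\to0$ weakly in $L^2$, and $Z/\ep\to0$ locally uniformly in the open half-plane. It follows that $(\cosh Z-1)/\ep^2\to0$ weakly in $H^2$. Since $\rho$ converges uniformly, the assertion holds in this case too.

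Now add (\ref{cosh}) to the corresponding formula for $G_-$, use (\ref{kin}), and integrate the terms containing $dh_\pm$ by parts. Since $a_0(1)\rho^2=(1+o(1))a_0(s)$, we obtain (\ref{law}).

\step{6: conclusion} Suppose that the origin is not a tip, so that $\beta\ge0$. Insert (\ref{record}) and $V\le E$ in (\ref{law}) with $s=1/2$. Dividing by $\ep^2$, we get in the limit
$$1-2^{-\beta-1}\le\frac\beta{\beta+1}\,(1-2^{-\beta-1}),$$
which is false.

At a tip $\beta=-1$. Then (\ref{record}) and (\ref{law}) give $\int_{1/2}^1V=o(\ep^2)$ and $E(s)/\ep^2\to1$ for each $s\in[1/2,1]$. So $k/\ep^2\to1$ in $L^1(1/2,1)$. On the other hand $d\asymp V$, and (\ref{virial}) gives $\int\xi k=o(\ep^2)$ for every fixed $\xi$ supported in $(1/2,1)$. This is again a contradiction. \qed

\noindent{\bf Proof of Theorem \ref{model}.} By Lemma \ref{one} and (\ref{kin}), each strand satisfies $\tau'=-an_+-bn_-$. If the origin is not a tip, the strands are therefore $C^{1,1}$ up to the origin, with distinct tangents. Formula (\ref{ball}) with constant $X$ gives
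\begin{equation}\label{J}
\sum_i\tau_i(r)=\int_{\partial B_r}Te_r .
\end{equation}
The right-hand side is $O(r)$, so the tangents at the origin add up to zero. This is case (i).

Let the origin be a tip. There is one strand, with curvature $O(1/r)$. It remains to prove that $\Theta=1$ and that the tangent converges at a power rate. For minimizers this is known \cite{AM,DLFG}; we give a direct argument.

Fix a radius $r=e^t$ for which (\ref{J}) holds. Rescale it to $1$, and rotate so that the strand meets the circle at $\theta=\pi$. On $-\pi<\theta<\pi$ write
$$v=\kappa\cos\frac\theta2+\tilde v,\qquad \partial_rv=\frac\kappa2\cos\frac\theta2+\tilde q,\qquad Q(t):=\int_{-\pi}^\pi(\tilde v_\theta^2+\tilde q^2)\,d\theta,$$
with $\tilde v$ orthogonal to $\cos(\theta/2)$. Then $M:=M(0,r)=\pi\kappa^2/2+O(Q)$. Expanding the two components of (\ref{J}) gives
\begin{equation}\label{Jexp}
-\tau\cdot e_1=\frac{\pi\kappa^2}2+\kappa\int\tilde q\cos\frac\theta2\,d\theta+O(Q),\qquad|\tau\cdot e_2|\lesssim\sqrt Q .
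\end{equation}
The inequality $H'\ge H/2$ reads $\int v(\partial_rv-v/2)\,d\theta\ge0$. So the middle term in the first formula is at least $-CQ$, and $M-1\lesssim Q$.

Put $n(t)=\sqrt M$. By (\ref{carl}) and the spectral gap in Wirtinger's inequality,
$$n''+n'\ge\max\{0,\ c_0Q-C(n')^2\}$$
for some $c_0>0$. Thus $e^tn'$ is nondecreasing, and $0\le n'(t)\lesssim n(t+1)-n(t)\to0$ as $t\to-\infty$. For small $r$ we obtain $n''+2n'\ge c_0Q$. In particular $Q$ is integrable near $-\infty$. Taking radii along which $Q\to0$ in (\ref{Jexp}), we find $\Theta=1$.

Now $\eta=n-1\ge0$ satisfies $\eta''+2\eta'\ge(\gamma^2+2\gamma)\eta$ for some $\gamma>0$. So $e^{(2+\gamma)t}(\eta'-\gamma\eta)$ is nondecreasing and tends to zero at $-\infty$. Hence $\eta'\ge\gamma\eta$, so $\eta\lesssim e^{\gamma t}$ and $\int_{-\infty}^tQ\lesssim e^{\gamma t}$.

The angle $\alpha$ between $\tau$ and the radius is Lipschitz in $t$, and $|\alpha|\lesssim\sqrt Q$ by (\ref{Jexp}). Therefore $|\alpha|\lesssim e^{\gamma t/3}$. Since $d\theta_1/dt=\tan\alpha$, the tangent converges at a power rate. With the curvature bound, this shows that $\tau$ is H\"older continuous up to the origin. By Lemma \ref{growth} we are in case (ii). \qed

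\section{The general case}

We now use the second variation.

\begin{theorem}\label{main}
Let $(u,K)$ be a stable critical point of (\ref{ms}). Then $K$ is regular at each of its points. The tips and the junctions of three or more arcs form a locally finite subset of $\Om$, and away from them $K$ is a curve of class $C^\infty$.
\end{theorem}

The proof rests on the following lemma.

\begin{lemma}\label{islands}
Let $(u,K)$ be a stable critical point and let $x_0\in\Om$. If $\delta>0$ is small enough, $K\cap B_\delta(x_0)$ contains no nonempty compact set that is relatively open in $K$.
\end{lemma}

\proof Take $x_0=0$ and fix a disc $B_R\subset\subset\Om$ in which $u$ is bounded. Let $S\subset K\cap B_\delta$ be a set as in the statement, and let $L=\mu(S)>0$. Below, constants do not depend on $S$ or $\delta$, and $o(1)$ refers to $\delta\to0$. Note that $L\le\mu(B_\delta)=o(1)$.

\step{1: a family of variations} Let $j$ be the jump of $u$, so that $Du=\nabla u\,dx+j\nu\mu$. Let $\omega$ be the restriction to $S$ of the complex measure $j\tau\mu$. Its total variation is at most $CL$. For a real affine function $f$ and a M\"obius map $m$ close to the identity, define the double layer potential
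$$\psi_{f,m}(z)=\frac1{2\pi}\,\im\int\frac{f(\zeta)\,m'(\zeta)}{z-m(\zeta)}\,d\omega(\zeta).$$
Put $\psi_f=\psi_{f,{\rm id}}$ and $u_1=\psi_1$. We always write $\nabla$ for the absolutely continuous part of the derivative.

The function $u_1$ is harmonic off $S$ and has jump $j$ on $S$. The field $\nabla u_1$ is divergence free in the whole plane. So $u_2=u-u_1$ is harmonic near $S$, and $g=\partial_1u_2-i\partial_2u_2$ is holomorphic there. In particular $\nabla u_1\in L^2(\R^2)$.

Similarly, $\psi_f$ has jump $fj$ and differs from $fu_1$ near $S$ by an $H^1$ function. The field $\nabla\psi_f$ is square integrable and divergence free, so
\begin{equation}\label{norm}
\|\nabla\psi_f\|_2=\sup\Big\{\int_Sfj\,\partial_\tau\eta\,d\mu:\ \eta\in C_c^\infty(\R^2),\ \|\nabla\eta\|_2\le1\Big\}.
\end{equation}
Finally, $\psi_{f,m}\circ m-\psi_f$ is constant. By conformal invariance, $\|\nabla\psi_{f,m}\|_2=\|\nabla\psi_f\|_2$. We put $E=\|\nabla u_1\|_2^2$.

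Let $\chi$ be a cut-off function equal to one in $B_{R/2}$ and supported in $B_R$. Put $\varphi=\psi_{f,m}-u_1$ and consider the pair
\begin{equation}\label{pair}
\big(u+\chi\varphi,\ (K\setminus S)\cup m(S)\big).
\end{equation}
We have $\int\nabla u_1\cdot\nabla(\chi\varphi)=\int\nabla u_1\cdot\nabla\varphi$. The field $\nabla u-\nabla u_1$ is divergence free in $B_R$ and smooth near the jumps of $\varphi$, so its product with $\nabla(\chi\varphi)$ can be integrated by parts. It follows that the energy of (\ref{pair}) exceeds that of $(u,K)$ by
\begin{equation}\label{change}
\|\nabla\psi_f\|_2^2-E-2\,\im\int\big(f\,g(m)\,m'-g\big)\,d\omega+\int_S(|m'|-1)\,d\mu+{\cal R},
\end{equation}
where
$${\cal R}=\int|\nabla(\chi\varphi)|^2-\int|\nabla\varphi|^2\le C\sup_{R/2\le|z|\le R}(|\varphi|+|\nabla\varphi|)^2 .$$

We let $f$ and $m$ depend smoothly on $t$, with $f=1$ and $m={\rm id}$ at $t=0$. Choose diffeomorphisms equal to $m$ near $S$, and to the identity near $K\setminus S$ and outside $B_R$. Pulled back by them, the pairs (\ref{pair}) form a smooth path of the kind allowed in Section 2. So the coefficient of $t$ in (\ref{change}) is zero, and the coefficient of $t^2$ is nonnegative.

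The remainder ${\cal R}$ is of order $t^2$. If $\partial_tf$ is bounded on $S$ and the coefficients of $m$ have bounded derivatives, its contribution to the coefficient of $t^2$ is at most $CL^2$.

The first order conditions for $f=1+t$, $m={\rm id}$ and for $f=1$, $m=(1+t)z$ are
\begin{equation}\label{first}
E=\im\int g\,d\omega,\qquad L=2\,\im\int(zg)'\,d\omega=2E+2\,\im\int zg'\,d\omega .
\end{equation}

\step{2: translations} Let $\sigma\in\R$. Take $m=z+t$ with $f=1+t\sigma x_1$, and then $m=z+it$ with $f=1+t\sigma x_2$. Add the two second order conditions. The terms containing $g''$ cancel, and we get
$$2\sigma\,\im\int zg'\,d\omega\le\sigma^2\big(\|\nabla\psi_{x_1}\|_2^2+\|\nabla\psi_{x_2}\|_2^2+C\delta^2L^2\big)+CL^2 .$$
Optimizing in $\sigma$ gives
\begin{equation}\label{transl}
\Big|\im\int zg'\,d\omega\Big|\lesssim L\,\big(\|\nabla\psi_{x_1}\|_2+\|\nabla\psi_{x_2}\|_2+\delta L\big).
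\end{equation}

We estimate these norms by (\ref{norm}). Given $\eta$ with $\|\nabla\eta\|_2\le1$, subtract its mean on $B_{2\delta}$, and multiply by a standard cut-off function that equals one on $B_\delta$ and is supported in $B_{2\delta}$. By Poincar\'e's inequality the resulting function $\tilde\eta$ satisfies $\|\nabla\tilde\eta\|_2\lesssim1$ and $\|\nabla(x_l\tilde\eta)\|_2\lesssim\delta$. On $S$ we have
$$x_l\,\partial_\tau\eta=\partial_\tau(x_l\tilde\eta)-\tau_l\,\tilde\eta .$$
By (\ref{norm}) with $f=1$, the first term contributes at most $C\delta\sqrt E$. Since $j$ is bounded and $\Delta w=\mu$, the second contributes at most
$$C\int|\tilde\eta|\,d\mu=-C\int\nabla w\cdot\nabla|\tilde\eta|\lesssim\|\nabla w\|_{L^2(B_{2\delta})}=o(1).$$
Inserting these bounds in (\ref{transl}) and (\ref{first}) gives $E\le L/2+CL\delta\sqrt E+o(L)$. Hence, for small $\delta$,
\begin{equation}\label{EL}
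E\le L .
\end{equation}

\step{3: a dilation} Put $A=\im\int(z^2g')'\,d\omega$. Take $f=1+t$ and $m=(1+2t)z$. Then
$$g(m)m'=g+2t(zg)'+2t^2(z^2g')'+O(t^3),$$
and the length is linear in $t$. By (\ref{first}), the second order condition is $E-2L-4A+CL^2\ge0$. With (\ref{EL}) this yields
\begin{equation}\label{upper}
4A\le-L+CL^2 .
\end{equation}

\step{4: M\"obius maps} Take $f=1$ and
$$m=\frac z{1-tbz}+ta=z+tX+t^2b^2z^3+O(t^3),\qquad X=a+bz^2 .$$
The coefficient of $t^2$ in $g(m)m'$ is $(\frac12g'X^2+b^2z^3g)'$. The coefficient of $t^2$ in $|m'|$ is $O(\delta^2)$ on $S$.

We use $(a,b)=(1,-1)$ and $(a,b)=(i,i)$. The two values of $b^2$ add up to zero, and the two values of $X^2$ add up to $-4z^2$. So the sum of the two second order conditions is
$$4A+C\delta^2L+CL^2\ge0 .$$
Together with (\ref{upper}) this gives $1\lesssim\delta^2+L$, which is false for small $\delta$. \qed

\noindent{\bf Proof of Theorem \ref{main}.} Let $x_0\in K$, and let $B=B_\delta(x_0)$ with $\delta$ as in Lemma \ref{islands}. In a compact metric space each component is the intersection of the open and closed sets that contain it. So a component of $K\cap\overline B$ that does not meet $\partial B$ would lie in a compact, relatively open subset of $K\cap B$. By the lemma, every component meets $\partial B$.

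Each component that meets $B_{\delta/2}(x_0)$ has length at least $\delta/2$, so there are finitely many of them. Those that do not contain $x_0$ are at a positive distance from it. Thus $K$ is connected near $x_0$, and Theorem \ref{model} applies.

The descriptions (i) and (ii) show that the tips and the junctions with $N\ge3$ have no accumulation point in $\Om$. Near any other point $K$ is a $C^{1,1}$ curve, and its curvature is the jump of $|\nabla v|^2$. Since $v$ is harmonic on each side and vanishes on the curve, the Schauder estimates give $C^\infty$ regularity by induction. \qed

\noindent{\bf Remark.} The list of junctions cannot be shortened. Let $\Om$ be a disc, let $K$ be a union of radii whose unit vectors add up to zero, and let $u$ be constant in each sector. The length of $\Phi_t(K)$ is convex in $t$, with zero derivative at $t=0$, and the Dirichlet integral is nonnegative and vanishes at $t=0$. So $(u,K)$ is a stable critical point.

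\medskip
\noindent{\bf Remark.} Minimizers of (\ref{ms}) are stable critical points, and for them $N\le3$ in case (i). Otherwise two consecutive arcs would form an angle of at most $\pi/2$. Replacing them in $B_r(x_0)$ by three segments meeting at equal angles saves a length of order $r$. Since $\nabla u$ is bounded, it costs only $O(r^2)$ in the Dirichlet integral. So Theorem \ref{main} contains the theorem of \cite{Dea} for the functional (\ref{ms}). It also shows that $\nabla u$ is locally in weak $L^4$ for every stable critical point.

\medskip
\noindent{\bf Remark.} We can now return to the question of \cite{DMM}. A smooth curve satisfying (a), (b) and (c) is analytic, by the hodograph method of \cite{KLM}. By \cite{MM}, a solution of these conditions with a nonzero jump along an analytic curve minimizes (\ref{ms}) near the curve, among functions with the same boundary values. Theorem \ref{main} supplies the regularity that these results assume. A stable critical point is therefore a minimizer in a neighbourhood of every point of $K$ at which $u$ has a nonzero jump, apart from a locally finite set.

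\end{document}
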